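# Non-uniqueness of bounded classical solutions of the Landau–Coulomb and non-cutoff Boltzmann equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct Hölder continuous, arbitrarily small initial data, compactly supported in velocity, from which the spatially inhomogeneous Boltzmann equation without angular cutoff has two distinct solutions. Both solutions are bounded, rapidly decaying in velocity, continuous up to $t=0$, and smooth for $t>0$. The result holds for every soft potential with angular singularity $s>1/2$. It also holds for the Landau equation with every soft potential, including the Coulomb potential.

## 1. Introduction

We consider
$$\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad f|_{t=0}=f_{\rm in}\ge0,\qquad x,v\in\mathbb R^3, \tag{1.1}$$
with one of the following two operators.

**Boltzmann.** With the usual notation and symmetrization,
$$Q(g,F)=\iint|v-v_*|^\gamma b(\cos\theta)\,(g'_*F'-g_*F)\,d\sigma\, dv_*,\qquad \sin\theta\, b(\cos\theta)\asymp\theta^{-1-2s}\mathbf 1_{\theta\le\pi/2},$$
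where $-3<\gamma<0$ and $\frac12<s<1$.

**Landau.** With $\Pi(u)$ the projection on $u^\perp$,
$$Q(g,F)=\nabla_v\cdot\int|v-v_*|^{\gamma+2}\,\Pi(v-v_*)\,(g_*\nabla F-F\nabla g_*)\,dv_*,$$
where $-3\le\gamma<0$. In this case we set $s=1$.

### Known results

He, Ji and Li [HJL] proved existence, uniqueness and Gevrey smoothing for the Boltzmann equation with soft potentials. Their data lie in $H^3_xL^2_v$, have Gaussian decay, and are away from vacuum. They proposed $L^\infty_xL^2_v$ with polynomial decay as the natural space for existence and uniqueness.

Henderson, Snelson and Tarfulea [HST1, HST2] constructed classical solutions of both equations from bounded, polynomially decaying data, which may contain vacuum. They proved uniqueness for Hölder data without vacuum. In [HST2] they state the uniqueness or non-uniqueness of their solutions as an open question. Alonso, Gualdani and Sun [AGS] suggested that bounded solutions of both equations may be unique. For the homogeneous Landau–Coulomb equation this is a theorem of Fournier [F].

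The most recent low-regularity uniqueness theorems are those of Wang [W] for uniformly continuous Landau solutions, and of Deng and Sakamoto [DS] for Boltzmann solutions with logarithmic regularity. Both assume a uniform lower bound. Non-uniqueness was recently obtained for the hard-sphere equation [O], in the much larger class of renormalized solutions with finite-entropy data.

### The result

**Theorem.** *Let $Q$ be either operator above, and let $0<\alpha<2s-1$ and $\epsilon_0>0$. There are $T>0$ and $f_{\rm in}\ge0$, supported in $|v|\le2$, with $\|f_{\rm in}\|_{C^\alpha(\mathbb R^6)}\le\epsilon_0$, such that (1.1) has two nonnegative solutions*
$$f,\tilde f\in C([0,T]\times\mathbb R^6)\cap C^\infty((0,T]\times\mathbb R^6),\qquad \sup\,\langle v\rangle^q(f+\tilde f)<\infty\ \text{ for all }q,$$
*and $f(t)\ne\tilde f(t)$ along a sequence $t\to0$. The datum is compactly supported in the Boltzmann case and periodic in $x$ in the Landau case.*

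Thus uniqueness fails in the class of [HST1, HST2], and hence in polynomially weighted $L^\infty_xL^2_v$. The no-vacuum hypothesis in the uniqueness theorems of [HST1, HST2] cannot be dropped.

The theorem covers the inverse power potentials $r^{1-p}$ with $2<p<3$. It also covers the Landau–Coulomb equation, where the datum can have any Hölder exponent below $1$. It makes no claim for $s\le\frac12$, or for data bounded away from vacuum.

### The mechanism

Consider a bounded beam whose vertical velocities have spread $\lambda\ll1$. Its density can be of order $\lambda$, while a density of order $\lambda^{2s}\ll\lambda$ already blurs velocity structure at scale $\lambda$. Very thin beams can therefore interact strongly even when their amplitude is small.

We use such beams to build a switch. A *packet* passes three absorbing gratings, aligned so that no straight line passes through all three. This is the moiré deflectometer of atom optics [OBRSZ]. Each grating is itself a beam of the gas, called a *mask*, which focuses on the packet for an instant.

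An undisturbed packet is completely absorbed. If a sheet of gas follows each grating, the packet is blurred and the fraction $5^{-3}$ of it survives. The same three sheets can switch many packets in succession. The survivors then merge into three heavier sheets, which control the next switch.

An infinite chain of switches accumulating at $t=0$ has two consistent states: all off and all on. (Cascades accumulating at the initial time are a familiar source of non-uniqueness; see [D].)

## 2. Tools

Write $x=(y,z)$ and $v=(w,\zeta)$, with $y,w\in\mathbb R^2$ *horizontal* and $z,\zeta\in\mathbb R$ *vertical*. Put
$$\mathsf T=\partial_t+v\cdot\nabla_x,\qquad \kappa=\gamma+2s\in(-2,2).$$
A function $F$ is *free* if $\mathsf TF=0$. For fixed $\theta$, the function $X(\theta)=(Y(\theta),Z(\theta))=x+(\theta-t)v$ is free.

We fix a smooth, radial, nonincreasing cutoff $\chi$, equal to $1$ on the unit ball, whose support is the ball of radius $2$.

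### 2.1. Local theory

We use the following known result. It is [HST2, Theorem 1.1 and the comments following it] for Boltzmann and [HST1, Theorem 1.2] for Landau, together with the a priori estimates by which those theorems are proved. For the weighted bounds see also [GHS, Theorem 1.1].

**Local existence.** *Let $f_{\rm in}$ be continuous with $0\le f_{\rm in}\le\mathbf 1_{|v|\le2}$. Suppose it has a positive lower bound on a ball of $\mathbb R^6$ (for Landau, also on the $\mathbb Z^3$-translates in $x$ of that ball). Then (1.1) has a solution $f$, continuous on $[0,T]\times\mathbb R^6$ and smooth for $t>0$, with*
$$0\le f\le C_q\langle v\rangle^{-q}\quad\text{for all } q. \tag{2.1}$$
*Here $T$ and $C_q$ do not depend on the datum. On compact subsets of $\{t>0\}$, the derivatives of $f$ obey bounds that depend on the datum only through the ball and the lower bound.*

Throughout, $f$ denotes such a solution.

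### 2.2. The collision operator

We have $Q(g,F)=D_gF+c_gF$, where $c_g=C\,g*|\cdot|^\gamma$, or $c_g=8\pi g$ in the Coulomb case. In particular $0\le c_f\le C$. For Landau,
$$D_gF(v)=\int g(v+u)\,|u|^\kappa\operatorname{tr}\big(\Pi(u)\nabla^2F(v)\big)\,du .$$
For Boltzmann, the cancellation lemma and Carleman's representation (see [S]) give
$$D_gF(v)=\int g(v+u)\ {\rm p.v.}\!\!\int_{\xi\perp u,\ |\xi|\le|u|}\big(F(v+\xi)-F(v)\big)K(|u|,|\xi|)\,d\xi\,du,$$
with $K\asymp|u|^\kappa|\xi|^{-2-2s}$.

Let $a_g=|g|*_v|\cdot|^\kappa$. We say that $F$ has *size $M$ and scale $\ell$* if $|\nabla_v^iF|\le CM\ell^{-i}$ for $i\le2$. Splitting the inner integral at $|\xi|=\ell$ gives, for such $F$,
$$|D_gF|\le CM\ell^{-2s}a_g. \tag{2.2}$$

The same formulas give $D_ge^{i\eta\zeta}=-\sigma_g(\eta)e^{i\eta\zeta}$, where $\sigma_g(\eta)=g*_v\Sigma_\eta$ and
$$0\le\Sigma_\eta(u)\le C|\eta|^{2s}|u|^\kappa,\qquad \Sigma_\eta(u)\ge c|\eta|^{2s}|u|^\kappa\ \text{ if } |u_3|\le\tfrac12|u|,\ |\eta||u|\ge1. \tag{2.3}$$

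We also have $\int Q(f,F)\,dv=0$. In the weak formulation, the kernel acting on a test function $\psi$ is bounded by $C\|\psi\|_{C^2_v}(|u|^{\gamma+1}+|u|^{\gamma+2})$. Hence, by (2.1),
$$\Big|\int Q(f,F)\psi\,dv\Big|\le C\|\psi\|_{C^2_v}\int|F|\langle v\rangle^2dv. \tag{2.4}$$

Suppose $F\ge0$ has size $M$, scale $\ell$, and support in a compact set $S\subset\mathbb R^6$. Then $Q(f,F)\ge D_fF$ everywhere, $Q(f,F)\ge0$ off $S$, and $Q(f,F)$ has integral zero. So (2.2) gives
$$\|Q(f,F)\|_1\le CM\ell^{-2s}\int_Sa_f . \tag{2.5}$$

### 2.3. Barriers

A *barrier* is a family $F(t)$ of smooth compactly supported functions of $(x,v)$, which is $C^1$ in $t$ apart from finitely many jumps. Its *upper cost* is
$$\int\big\|(Q(f,F)-\mathsf TF)_+\big\|_1\,dt+\sum_{\rm jumps}\big\|(F(t-)-F(t+))_+\big\|_1 .$$
Its *lower cost* is the upper cost of $-F$. Costs are subadditive. An upper barrier can be raised, and a lower barrier lowered, at no cost.

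In a barrier "from $F_0$ to $F_1$" we count the jumps at the two endpoints. Thus $F_0$ and $F_1$ need not be smooth.

**Lemma 1.** *Let $0\le\psi\le1$ be smooth, free and compactly supported, with $x$-support in a set $\Omega$. Over any time interval, the increase of $\int(f-F)_+\psi$ is at most the upper cost of $F$ plus*
$$C\int\|\psi\|_{C^2_v}\int_{x\in\Omega}(f+|F|)\langle v\rangle^2\,dx\,dv\,dt. \tag{2.6}$$
*The same holds for $\int(F-f)_+\psi$ with the lower cost.*

*Proof.* This is Kato's inequality. The difference $u=f-F$ solves $\mathsf Tu=Q(f,u)+r$, with $r=Q(f,F)-\mathsf TF$. For convex $\beta$ we have $\beta'(u)D_fu\le D_f\beta(u)$. Therefore
$$\mathsf T\beta(u)\le Q(f,\beta(u))+c_f\big(u\beta'(u)-\beta(u)\big)+\beta'(u)r .$$
Integrate against $\psi$, use (2.4), and let $\beta$ tend to the positive part. At a jump, $\int u_+\psi$ increases by at most $\|(F(t-)-F(t+))_+\|_1$. For the second statement replace $u$ by $-u$. ∎

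The next lemma describes the damping of an oscillation by an approximately known field $G$.

**Lemma 2.** *On a time interval $I$, assume the following.*

- *$E\ge0$ is free, with size $M$, scale $\Lambda$ and compact support $S=S(t)$.*
- *$G\ge0$ is smooth, $|(\nabla_v,|I|\nabla_x)^iG|\le\Lambda^{-i}\bar G$ for $i\le2$, and $a_{\bar G}\le\bar a$ on $S$.*
- *$|f-G|\le\delta G+e$ over the $x$-projection of $S$, where $0\le\delta\le1$ and $e\ge0$.*
- *$\phi$ is free and affine in $(z,\zeta)$, with $\partial_\zeta\phi=\eta(t)$ and $|\eta|\le\bar\eta$.*

*Put $\bar\tau=1+|I|\bar\eta^{2s}\bar a$, and suppose $\mu:=(\bar\tau/(\Lambda\bar\eta))^s\le1$. Let $\tau$ solve $\mathsf T\tau=\sigma_G(\eta(t))$, with $\tau=0$ at the start of $I$. Set*
$$u^\pm=E\,\big[e^{-\tau}\cos\phi\pm\delta(1-e^{-\tau})\big].$$
*Then*
$$\pm(D_f-\mathsf T)u^\pm\le CM\bar\eta^{2s}(a_e+\mu\bar a)\ \text{ on }S,\qquad \int_{S^c}|(D_f-\mathsf T)u^\pm|\le CM\Lambda^{-2s}\int_Sa_f .$$

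*Proof.* The function $\tau\ge0$ is the integral of $G*\Sigma_\eta$ along free lines. Differentiating under this integral gives $|\nabla^i_v\tau|\le C\bar\tau\Lambda^{-i}$ on $S$. So $\mathcal A=Ee^{-\tau}$ has size $M$ and scale $\Lambda/\bar\tau$.

Use the product rule for $D_f$, and estimate the cross term by Cauchy–Schwarz. Together with (2.2), this gives
$$|D_f(\mathcal A\cos\phi)+\sigma_f\mathcal A\cos\phi|+|D_f(E-\mathcal A)|\le CM\mu\bar\eta^{2s}a_f .$$
Also $\mathsf Tu^\pm=\sigma_G\mathcal A(-\cos\phi\pm\delta)$. Hence
$$\pm(D_f-\mathsf T)u^\pm\le\mathcal A\,\big(|\sigma_f-\sigma_G|-\delta\sigma_G\big)+CM\mu\bar\eta^{2s}a_f .$$
On $S$ we have $|\sigma_f-\sigma_G|\le\delta\sigma_G+\sigma_e$ and $a_f\le2\bar a+a_e$. This proves the first bound.

Since $|u^\pm|\le E$, off $S$ we have $|D_fu^\pm|\le Q(f,E)$. The second bound follows from (2.5). ∎

## 3. The initial datum

### 3.1. Parameters

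Fix $A$ so large that
$$(2s-1)(A-1)-1>\alpha A. \tag{3.1}$$
We use large exponents $k_1\ll k_2\ll k_3$, chosen in this order. The datum consists of *generations* $j\ge j_0$, where $j_0$ is chosen last. Generation $j$ has the parameters
$$\varepsilon=e^{-j^4},\qquad t_j=e^{-j^{9/2}},\qquad n=\lceil\varepsilon^{-1}\rceil,\qquad N=\lceil\varepsilon^{-7}\rceil,\qquad \Delta=\varepsilon^3t_j,$$
$$H=t_j^A,\qquad h=\varepsilon^{k_2}H,\qquad V=H/\Delta,\qquad\lambda=h/\Delta,\qquad \mathfrak u=\lambda^{2s}/\Delta,\qquad R=\varepsilon^{k_3}t_j .$$

Here $H$ and $R$ are the thickness and width of a packet, $V$ is its vertical speed, and $h$ is the grating period. A field $a_f\approx\mathfrak u$ blurs a grating in time $\Delta$.

We omit the index $j$ where possible. A prime denotes generation $j-1$, so $t'=t_{j-1}$. Put
$$\nu=R'/t',\qquad y_j=1000R\,e_1,\qquad \bar z_j(t)=\sum_{i\ge j}V_i(t-t_i).$$

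Constants never depend on $j$, on $j_0$, or on the truncation index $J$ introduced below. We write $a\lessapprox b$ for $a\le\varepsilon^{-o(1)}b$ as $j\to\infty$. We use three facts repeatedly.

- Every positive power of $t_j$ is eventually smaller than every power of $\varepsilon$.
- Corresponding parameters of consecutive generations have ratio $e^{O(j^{7/2})}\lessapprox1$.
- For each of $t_j,R,H,V,\nu$, the ratio of its value at $j+1$ to its value at $j$ tends to $0$.

Let $\vartheta=\min(1,2+\kappa)>0$. The symbol $\varepsilon^*$ denotes any quantity bounded by $\varepsilon^{\vartheta k_3-C}$, with $C$ independent of $k_3$. Only finitely many occur, so we can choose $k_3$ to make them all at most $\varepsilon^3$.

### 3.2. Packets

For $r=1,2,4$ let
$$P_r=\chi\Big(\frac{Y(t_j)-y_j}{rR}\Big)\,\chi\Big(\frac{Y(t')-y_{j-1}}{3rR'}\Big).$$
For $1\le p\le3n$, let $l_p\in\{0,1,2\}$ be the residue of $p$ modulo $3$. Define
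$$E_p=M\,P_1\,\chi\Big(\frac{Z(t_j)-\bar z_j(t_j)}H+200p\Big)\,\chi\Big(\frac{Z(t')-\bar z_j(t')}{H'}-40l_p-20\Big),\qquad \mathbf E_j=\sum_pE_p .$$
Each packet has mass $m\asymp MR^2\nu^2HH'/t'$ and scale $\gtrapprox H/t_j$. The amplitudes $M$ are fixed by prescribing the total masses $\mathcal M=\mathcal M_j=3nm$ as follows:
$$\mathcal M_{j+1}=j^5\,\mathfrak u\,\nu^{-\kappa}R^2H . \tag{3.2}$$

### 3.3. Masks

For $1\le p\le3n$ and $l=0,1,2$, define the *flash time* and *flash window*
$$t_{p,l}=t_j+(200p+40l)\Delta,\qquad I_{p,l}=[t_{p,l}-100R,\ t_{p,l}+100R],$$
and the free functions
$$\phi_{p,l}=\frac{Z(t_{p,l})}h+\frac12\mathbf 1_{l=2},\qquad \mathfrak h_{p,l}=\frac{Z(t_{p,l})-\bar z_{j+1}(t_{p,l})}H-40l .$$
The three flash times of a packet are equally spaced, so
$$\phi_{p,0}-2\phi_{p,1}+\phi_{p,2}=\tfrac12 . \tag{3.3}$$

Write $\|\phi\|=\operatorname{dist}(\phi,\mathbb Z)$. For $i=0,2,4$, choose a smooth $1$-periodic function $0\le\Gamma_i\le1$ with $|\Gamma_i^{(k)}|\le C\varepsilon^{-3k}$ for $k\le2$, and
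$$\Gamma_i=0\ \text{ for }\|\phi\|\le\tfrac1{10}+i\varepsilon^3,\qquad \Gamma_i=1\ \text{ for }\|\phi\|\ge\tfrac1{10}+(i+1)\varepsilon^3 .$$
Put $\Lambda_G=\varepsilon^4h/R$ and $\rho=(NV)^{2s}/(\varepsilon R)$. The masks are
$$G_{p,l}=\frac\rho{\Lambda_G}\,\chi\Big(\frac{Y(t_{p,l})-y_j}{20R}\Big)\,\chi\big(10(w-e_2)\big)\,\chi\Big(\frac{\mathfrak h_{p,l}}7\Big)\,\chi\Big(\frac\zeta{\Lambda_G}\Big)\,\Gamma_2(\phi_{p,l}),\qquad\mathbf G_j=\sum_{p,l}G_{p,l}.$$

### 3.4. The datum and its approximations

Define
$$f_{\rm in}=\sum_{j\ge j_0}(\mathbf E_j+\mathbf G_j)\big|_{t=0}.$$
In the Landau case we extend this function, and the approximations below, $\mathbb Z^3$-periodically. Sections 4–6 only involve the region $|x|<\frac12$.

Generation $j$ consists of $12n$ functions. Each has amplitude $t_j^{(2s-1)(A-1)-1+o(1)}$, and its gradient is larger by a factor at most $t_j^{-A-o(1)}$. By (3.1), the series converges in $C^\alpha$, and its norm is at most $\min(\epsilon_0,1)$ when $j_0$ is large.

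At $t=0$, generation $j$ is supported in $|v|\le2$ and $|x|=t_j^{1+o(1)}$. Its packets and its masks both have total mass $t_j^{\varpi+o(1)}$, where $\varpi=2s(A-1)+A+1$.

For $J\ge j_0$ and $\omega\in\{0,5^{-3}\}$ put
$$f^0=f^0_{J,\omega}=\sum_{j_0\le j\le J}(\mathbf E_j+\mathbf G_j)+\omega\,\mathbf E_{J+1}.$$
For both values of $\omega$, $f^0(0)\to f_{\rm in}$ uniformly as $J\to\infty$.

**In Sections 4–6, $f=f_{J,\omega}$ is the solution of §2.1 with datum $f^0(0)$.** We take $j_0$ so large that $2t_{j_0-1}\le T$.

### 3.5. Geometry at a switch

Let $\mathcal J_j=[t_j,t_j+10^3n\Delta]$, and let $\mathfrak h=(z-\bar z_{j+1}(t))/H$ be the *height*.

On $\operatorname{supp}P_4$ we have $|w-1000\nu e_1|\le25\nu$. On $\operatorname{supp}E_p$ we have $\zeta=\dot{\bar z}_j+O((nH+H')/t')$, and in particular $|\zeta|\le2V$. Since $n^2\Delta\le C\varepsilon t_j$, the following facts hold for $t\in\mathcal J_j$.

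**(G1)** The support of $P_r$ lies over $|y-y_j|\le(2r+o(1))R$. Packet $p$ lies in $|\mathfrak h-(t-t_{p,0})/\Delta|\le3$. Along each of its lines, $\mathfrak h$ increases at the rate $(1+o(1))/\Delta$.

**(G2)** The packets of generation $j+1$ lie in the three *sheets* $|\mathfrak h-40l-20|\le3$. The support of their function $P_4$ lies over $|y-y_j|\le25R$. Moreover
$$\int\mathbf E_{j+1}\,dv\le C\,\frac{\mathcal M_{j+1}}{R^2H},$$
even when the cutoffs are replaced by the indicators of their supports. The reverse inequality, with a constant $c>0$, holds where $|y-y_j|\le\frac52R$ and $|\mathfrak h-40l-20|\le\frac12$. Indeed, at such points the cutoffs at time $t_j$ equal $1$ for the packets assigned to sheet $l$.

**(G3)** During $I_{p,l}$, the mask $G_{p,l}$ lies in $|\mathfrak h-40l|\le15$. So in $x$-space it misses the sheets and all packets of generation $j$ except packet $p$.

## 4. The field seen by each beam

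Call a mass *negligible* if it is $O(\varepsilon^k)\mathcal M$ for every $k$. The first lemma says that $f$ is freely transported at scales polynomial in $\varepsilon$.

**Lemma 3.** *Let $t\le2t'$. Then*
$$\int_{|x|\le20t'}f\langle v\rangle^2\le t_j^{-1/2}\mathcal M.$$
*Let $\Omega\subset\{|x|\le20t'\}\times\mathbb R^3$, and let $\Omega^+$ be its $\varepsilon^{k_3+1}$-neighbourhood for the norm $|x|/t'+|v|$. Then*
$$\int_\Omega f(t)\langle v\rangle^2\le C\int_{\Omega^+}f^0(t)+\text{negligible}.$$

*Proof.* Put $U=t_j^{-\beta}$, with $\beta=1/(4\varpi+16)$. Use (2.1) with $\beta(q-5)\ge\varpi+1$. Then velocities $|v|>U$ contribute negligibly to all the integrals below.

The function $\varphi=\chi\big((|x|+Ut)/(100Ut')\big)$ satisfies $\mathsf T\varphi\le0$ for $|v|\le U$. By local conservation of mass, the mass in $|x|\le98Ut'$ is at most the initial mass in $|x|\le200Ut'$, plus a negligible term.

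Only generations with $t_i\le t_j^{1-\beta-o(1)}$ meet the larger ball. Their total mass is at most $t_j^{-\beta\varpi-o(1)}\mathcal M$. Hence
$$U^2\int_{|x|\le98Ut'}f\langle v\rangle^2\le t_j^{-1/3}\mathcal M. \tag{4.1}$$
This gives the first claim.

For the second, choose a smooth $\psi$ supported in $|v|\le2U$, with
$$\mathbf 1_{\Omega\cap\{|v|\le U\}}\langle v\rangle^2\le\psi\le\mathbf 1_{\Omega^+}\langle v\rangle^2 .$$
Extend it backwards from time $t$ as a free function. We can arrange $\|\psi\|_{C^2_v}\le CU^2\varepsilon^{-2k_3-2}$. By (2.4) and (4.1), $\int f\psi$ changes by at most $Ct'\varepsilon^{-2k_3-2}t_j^{-1/3}\mathcal M$, which is negligible. ∎

Define the free cutoffs
$$\psi_j=\chi\Big(\frac{v-1000\nu e_1}{50\nu}\Big)\chi\Big(\frac{X(0)}{t'}\Big),\qquad \psi_j^G=\chi\big(4(v-e_2)\big)\,\chi\Big(\frac{10Y(t_j)}{t_j}\Big)\chi\Big(\frac{X(0)}{t'}\Big).$$
The first equals $1$ near the packets of generation $j$, and the second equals $1$ near its masks. Each vanishes on all other beams.

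Every barrier below has $L^1$ norm at most $\varepsilon^{-C}\mathcal M$. So for these cutoffs and $t\le2t'$, Lemma 3 shows that the error (2.6) is negligible. The contribution of $c_fF$ to any cost is also negligible. We omit both from now on.

The *shadow* of a beam is the projection of its support to the $y$-plane. For packets we use the larger support of $P_4$.

**Lemma 4.**

*(a) For $t\le2t'$, the only beams whose shadows come within $R$ of the packets of generation $j$ are packets of generations $\ge j-1$, and masks of generation $j$ or $j-1$ during their own flash windows.*

*(b) For $t\in\mathcal J_j$, the only such beams are packets of generations $j$ and $j+1$, and a flashing mask of generation $j$.*

*(c) For $t\le2t_j$, the only beams whose shadows come within $R$ of $G_{p,l}$ are masks of generation $j$ and, during $I_{p,l}$, packets of generations $j$ and $j+1$.*

*Proof.* Up to errors $O(R_i)$, the beams of generation $i$ are located as follows.

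- The packets lie in the sector $|y_2|\le|y_1|/30$, at distance $\asymp\nu_i|t-t_i|$ from the origin.
- A mask with flash time $t_0=(1+o(1))t_i$ lies in the sector $|y_1|\le|y_2|/4$, with $y_2\in[\frac45,\frac65]\,(t-t_0)$.

We also have $\nu_{i+2}t_i\ll R_i=\nu_{i+1}t_i\ll\nu_it_i$.

Consider a packet and a mask, and let $i$ be the smaller of their generation indices. By the sector conditions, they can come within $R_i$ only where $|y|\le CR_i$. This forces $t=(1+o(1))t_i$. At that time, masks of generations $>i$ are at distance $\asymp t_i$ from the origin. So the mask belongs to generation $i$, and $|t-t_0|\le CR_i$.

Packets of generations $\ge i+2$ then lie in $|y|=o(R_i)$. The mask avoids that region, because it lies in $|y_1-1000R_i|\le|y_2|/4+50R_i$. Packets of generations $i$ and $i+1$ lie within $25R_i$ of $y_i$ by (G1) and (G2), which forces $|t-t_0|\le100R_i$.

For $t\le2t_j$, the bounds on $y_2$ separate the masks of generation $j$ from all other masks by $ct_j$.

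It remains to compare packets with packets. For $t\le2t'$, generation $j$ lies in $|y|\le CR'$, while generation $i\le j-2$ lies at distance $\asymp\nu_it_i\gg R'$. For $t\in\mathcal J_j$, generation $j$ lies within $9R$ of $y_j$, generation $j-1$ lies at distance $\gg R$, and generations $\ge j+2$ lie in $|y|=o(R)$. ∎

By Lemma 3, over each of these shadows $f$ is concentrated, up to negligible mass, near the beams listed in Lemma 4. Its mass there is at most a constant times theirs.

For a set $S\subset\mathbb R^6$ write $[g]_S=|S|^{-1}\int_Sa_g$. Only the part of $g$ over the $x$-projection of $S$ matters. We estimate this average by Fubini and the following bound, which uses $\kappa>-2$. If $\kappa\le0$, $B$ is a horizontal disc of radius $r$, and $\mathcal Z\subset\mathbb R$, then
$$\int_{B\times\mathcal Z}|v-v_*|^\kappa\,dv_*\le Cr^{2+\kappa}|\mathcal Z| . \tag{4.2}$$

**Lemma 5 (the masks arrive intact).** *For $j_0\le j\le J$ and $t\le2t_j$,*
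$$\|(f-\mathbf G_j)\psi_j^G\|_1\le\varepsilon^*\rho R^2H .$$

*Proof.* Use $\mathbf G_j$ as both upper and lower barrier. Fix one mask, let $S$ be its support without the factor $\Gamma_2$, and put $d=R+|t-t_{p,l}|$.

The mask has scale $\varepsilon^4h/d$, and $|S|\asymp R^2H\Lambda_G$. Each velocity section of $S$ lies in a disc of radius $CR/d$ times an interval of length $CH/d$. So for $g$ supported in $|v|\le2$,
$$[g]_S\le C\,\frac H{\Lambda_GR}\Big(\frac Rd\Big)^{1+\vartheta}\frac{\|g\|_1}{R^2H}.$$
Here we used (4.2) if $\kappa\le0$, and $|v-v_*|^\kappa\le C$ if $\kappa>0$.

By Lemmas 3 and 4(c), the relevant mass is at most $Cn\rho R^2H$, plus $C\mathcal M$ during $I_{p,l}$, plus a negligible remainder. By (2.5) and (3.2), the cost of this mask divided by $\rho R^2H$ is at most
$$\varepsilon^{-C}\Big[\int_0^{2t_j}\rho\Big(\frac Rd\Big)^{1+\vartheta}\Big(\frac dH\Big)^{2s}dt+R\,\mathfrak u\,\nu^{-\kappa}\Big(\frac RH\Big)^{2s}\Big],$$
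with $C$ independent of $k_3$.

Both $\rho R$ and $\mathfrak ut_j$ are at most $\varepsilon^{-C}(H/t_j)^{2s}$, and $\nu=\varepsilon^{o(1)}R/t_j$. Since $2s>\vartheta$, the displayed expression is at most
$$\varepsilon^{-C}\big[(R/t_j)^\vartheta+(R/t_j)^{1-\gamma}\big]=\varepsilon^*.$$
Sum over the $9n$ masks and apply Lemma 1. ∎

A *slab* is a freely transported set $\operatorname{supp}P_r\times S_0$, where $S_0\subset\{|\zeta|\le\nu\}$ is a parallelogram in the $(z,\zeta)$-plane whose $z$-projection always has length at least $H$. For example, $S_p=\operatorname{supp}E_p$ is a slab.

We have $|\operatorname{supp}P_r|\asymp R^2\nu^2$, and the $\zeta$-sections of $S_0$ have length at most $2|S_0|/H$. Use (4.2) when $\kappa\le0$ and $|v|\le2000\nu$, and bound the kernel directly otherwise. This gives, for every slab $S$,
$$[g]_S\le\frac C{R^2H}\int|g|\,(\nu+|v|)^\kappa\,dx\,dv. \tag{4.3}$$

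Let $G(t)$ be the mask of generation $j$ or $j-1$ that is flashing at time $t$, or $0$ if there is none. For every slab $S$ and every interval $I\subset[0,2t']$ we claim
$$\int_I[f-G]_S\,dt\lessapprox\mathfrak u|I|+\varepsilon^*\lambda^{2s}. \tag{4.4}$$
Indeed, by Lemmas 3 and 4(a), the non-negligible part of $f-G$ over $S$ has two components.

- The first has mass $\lessapprox\mathcal M$ and velocities $|v|\lessapprox\nu$. By (3.2) and (4.3) it gives the first term.
- The second is the mask error of Lemma 5. It has $|v|\asymp1$ and is present for a total time $\lessapprox nR$. It contributes $\varepsilon^*\rho R=\varepsilon^*\lambda^{2s}$.

When $I$ is a flash window, the right side of (4.4) is $\varepsilon^*\lambda^{2s}$.

## 5. The masks absorb

A mask gives the particles it hits a large vertical velocity. We bound these scattered particles by an explicit function. Put $\Lambda_W=\varepsilon^{-k_1}V$; for large $k_3$ this is much smaller than $\Lambda_G$. Define
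$$\hat E=MP_4\,\chi(\mathfrak h_{p,l}/6)\,\chi\big(\zeta/(2\Lambda_W)\big),\qquad W_{p,l}=\frac5N\,\hat E\,\Big(1-\chi\big(\zeta/(10^3V)\big)\Big).$$
The support $\hat S$ of $\hat E$ is a slab, and
$$M|\hat S|\lessapprox m\Lambda_Wt_j/H=\varepsilon^{-k_1-3}m. \tag{5.1}$$

**Lemma 6.** *Let $0\le\Theta\le1$ be free, with size $1$ and scale $\lambda$ on $I=I_{p,l}$. Let $O=\{\|\phi_{p,l}\|\le\frac1{10}\}$. On $I$ there are*

- *an upper barrier from $E_p\Theta$ to $E_p\Theta\mathbf 1_O+W_{p,l}$, and*
- *a lower barrier from $E_p\Theta$ to $E_p\Theta\mathbf 1_O$,*

*each of cost at most $C\varepsilon^3m$.*

*Proof.* Write $\phi=\phi_{p,l}$. The $Z(t_{p,l})$-marginal of $E_p$ is bounded by $Cm/H$ and supported in an interval of length $6H\gg h$. So the transition set $\frac1{10}<\|\phi\|\le\frac1{10}+5\varepsilon^3$ carries $E_p$-mass at most $C\varepsilon^3m$. We pay for it in the endpoint jumps.

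If two lines with $|\zeta|\le2\Lambda_G$ meet in $x$-space during $I$, their phases differ by $O(R\Lambda_G/h)=O(\varepsilon^4)$.

*Open slits.* By the last remark, the free function $E_p\Theta(1-\Gamma_0(\phi))$ misses the mask in $x$-space throughout $I$. It has scale $\lambda$. By (2.5) and (4.4), both of its costs are $\varepsilon^*m$. This function is the lower barrier, and it is one summand of the upper barrier.

*Closed slits.* It remains to find an upper barrier from $E_p\Gamma_4(\phi)$ to $W_{p,l}$. Put
$$\tilde E=MP_2\,\chi(\mathfrak h_{p,l}/3)\,\chi(\zeta/\Lambda_W)\,\Gamma_4(\phi).$$
The normalized Fejér kernel
$$\mathcal F(\zeta)=\frac1N+\sum_{k=1}^{N-1}b_k\cos\frac{2\pi k\zeta}{10NV},\qquad b_k=\frac2N\Big(1-\frac kN\Big),$$
is nonnegative and is at least $\frac12$ for $|\zeta|\le2V$. Also $\sum b_k\le1$. Hence $E_p\Gamma_4\le2\tilde E\mathcal F$.

Apply Lemma 2 to each cosine, with
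$$E=\tilde E,\quad G=G_{p,l},\quad\delta=0,\quad e=|f-G|,\quad\Lambda=\Lambda_W,\quad\bar\eta=1/V,\quad\bar a=C\rho .$$
Then $\bar\tau\le C\varepsilon^{-15}$ and $\mu=(\bar\tau\varepsilon^{k_1})^s$. Let $u_k^+$ be the resulting functions, and set
$$F=\frac2N\tilde E+2\sum_kb_ku_k^++\frac{t-\min I}{N|I|}\,\hat E .$$
At the start of $I$ we have $F=2\tilde E\mathcal F$.

For large $k_1$ we have $C\mu\bar\tau\le1/N$. Also $\hat E=M$ on $\operatorname{supp}\tilde E$. So the time derivative of the last term of $F$ dominates, pointwise, the error $CM\bar\eta^{2s}\mu\bar a$ of Lemma 2.

The errors involving $a_e$ cost $\varepsilon^*m$, by (4.4) and (5.1). The remaining errors are $Q(f,\tilde E)$, $Q(f,\hat E)$, and the off-support terms of Lemma 2. By (2.5), (4.4) and (5.1), they cost at most
$$CM|\hat S|\Lambda_W^{-2s}\rho R+\varepsilon^*m\lessapprox\varepsilon^{(2s-1)k_1-18}m+\varepsilon^*m .$$
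Since $2s>1$, this is at most $C\varepsilon^3m$ for large $k_1$.

For $|t-t_{p,l}|\le R$, every line in $\operatorname{supp}\tilde E$ sees mask density at least $c\rho$. The relative velocities are nearly horizontal and of size $\asymp1$. By (2.3), at the end of $I$ every mode has
$$\tau\ge c\rho R(NV)^{-2s}=c/\varepsilon.$$
So at that time $F\le5\hat E/N$.

Finally, by (5.1), the jump from $5\hat E/N$ to $W_{p,l}$ costs at most $CN^{-1}M|\hat S|V/\Lambda_W\lessapprox\varepsilon^4m$. ∎

Let $W_j(t)$ be the sum of the $W_{p,l}$ over the flashes completed by time $t$. We record three consequences.

**The scattered particles leave.** They have $|\zeta|\ge10^3V$. So $W_{p,l}$ leaves the region $|\mathfrak h|\le200$ within time $\Delta$ of its flash and does not return. By (5.1),
$$\int_{\mathcal J_j}\int_{|\mathfrak h|\le200}W_j\le\frac{Cn}N\,\frac{M|\hat S|}{\Lambda_W}\int_{10^3V}^{4\Lambda_W}\frac H\zeta\,d\zeta\lessapprox\frac{n\,m\,t_j}N\le C\varepsilon^3m\Delta. \tag{5.2}$$
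For $t\in\mathcal J_{j-1}$, $W_j$ is supported in $|z|\ge500Vt'$. The region $|\mathfrak h'|\le200$ of the next switch lies in $|z|\le5Vt'$. So $W_j$ vanishes on that region.

**Free motion is cheap.** By these facts, (G3) and Lemma 4(a), up to time $2t'$ the function $W_{p,l}$ meets no mask in $x$-space after its own flash. Likewise $E_p$ meets no mask outside its own three flashes. Both functions have scale $\gtrapprox H/t_j$.

By (2.5), (4.4) and (5.1), carrying either function freely through the remaining times costs
$$\lessapprox\varepsilon^{-k_1-3}m\cdot\mathfrak ut_j(t_j/H)^{2s}=\varepsilon^{2s(k_2-3)-k_1-6}m. \tag{5.3}$$
We take $k_2$ large enough that this cost is at most $\varepsilon^3m$.

**An unconditional upper bound.** At each flash, apply Lemma 6 with $\Theta=1$, and then raise $E_p\mathbf 1_O$ back to $E_p$. By (5.3) and Lemma 1, for $t\le2t'$ outside the flash windows of generation $j$,
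$$\|(f-\mathbf E_j-W_j)_+\psi_j\|_1\le C\varepsilon^3\mathcal M. \tag{5.4}$$

## 6. Each generation copies the state of the previous one

Put $\delta_j=100e^{-j^2}$.

**Proposition 7.** *For $j_0\le j\le J+1$ and $t\in\mathcal J_{j-1}$,*
$$\big\|\big(f-(1+\delta_j)\omega\mathbf E_j-W_j\big)_+\psi_j\big\|_1+\big\|\big((1-\delta_j)\omega\mathbf E_j-f\big)_+\psi_j\big\|_1\le\varepsilon_j^{1/2}\mathcal M_j, \tag{6.1}$$
*where $W_{J+1}=0$.*

*Proof.* We use downward induction on $j$. Generation $J+1$ has no masks, so for it (6.1) follows from (5.3) and Lemma 1, with the barrier $\omega\mathbf E_{J+1}$. Now let $j\le J$, and assume (6.1) for $j+1$.

**Step 1: the field on a packet.** Fix $p$. Let $I_p$ be the interval $[t_{p,0},t_{p,0}+120\Delta]$ with the flash windows removed. We claim that for $t\in I_p$, over the $x$-projection of $S_p$,
$$|f-\omega\mathbf E_{j+1}|\le\delta_{j+1}\,\omega\mathbf E_{j+1}+e,\qquad\int_{I_p}[e]_{S_p}\,dt\le Cj^5\varepsilon_{j+1}^{1/2}\lambda^{2s}. \tag{6.2}$$

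This projection lies in $|\mathfrak h|\le200$, where $W_{j+1}=0$. By (G1), it misses all other packets of generation $j$. By Lemmas 3 and 4(b), over it we have $f=f\psi_{j+1}+f\psi_j$ up to negligible mass.

By the induction hypothesis, $f\psi_{j+1}$ contributes mass at most $\varepsilon_{j+1}^{1/2}\mathcal M_{j+1}$ to $e$ at each time.

We put all of $f\psi_j$ into $e$. By (5.4) and (5.2), its time-integrated mass over the projection is at most
$$C\Delta(m+\varepsilon^3\mathcal M)\lessapprox\varepsilon\Delta\mathcal M_{j+1}.$$
This is where amplification occurs: only one of the $3n$ packets is present at a time.

Since $\varepsilon_{j+1}=\varepsilon^{1+o(1)}$, the second contribution is smaller than the first. Both have velocities $|v|\le C\nu$. Now (4.3) and (3.2) give (6.2).

We next build barriers for packet $p$. They equal $E_p$ until the first flash. Each flash adds a function $W_{p,l}$ to the upper barrier, which is then carried freely. By Lemma 6 and (5.3), all these parts cost $C\varepsilon^3m$. It remains to specify the barriers on $I_p$.

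**Step 2: $\omega=0$.** Fix a smooth $1$-periodic function $0\le\Gamma\le1$, equal to $1$ for $\|\phi\|\le\frac1{10}$ and supported in $\|\phi\|<\frac18$.

After each flash, raise $\mathbf 1_O$ to $\Gamma(\phi_{p,l})$. Apart from the $W_{p,l}$, the upper barrier is then successively
$$E_p\Gamma(\phi_{p,0}),\qquad E_p\Gamma(\phi_{p,0})\Gamma(\phi_{p,1}),\qquad E_p\Gamma(\phi_{p,0})\Gamma(\phi_{p,1})\Gamma(\phi_{p,2}).$$
The last function vanishes identically, by (3.3). The first two are free and have scale $\lambda$. By (2.5) and (6.2), carrying them between flashes costs at most $Cj^5\varepsilon_{j+1}^{1/2}m$. No lower barrier is needed, since $f\ge0$.

**Step 3: $\omega=5^{-3}$.** Let $L=\lceil e^{j^2}\rceil$. We use Selberg's polynomials [M, Chapter 1]. These are trigonometric polynomials $\Gamma^\pm$ of degree at most $L$ with
$$\Gamma^-\le\mathbf 1_{\|\phi\|\le1/10}\le\Gamma^+,\qquad \int_0^1\Gamma^\pm=b_0^\pm:=\frac15\pm\frac1{L+1}.$$
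Their Fourier coefficients differ from those of the indicator by at most $1/(L+1)$. So we can write
$$\Gamma^\pm(\phi)=b_0^\pm+\sum_{k=1}^Lb_k^\pm\cos(2\pi k\phi+\varphi_k^\pm),\qquad b_k^\pm\ge0,\qquad\sum_{k\ge1}b_k^\pm\le C\log L .$$

Suppose that just before flash $l$ the barriers are $c^\pm E_p$, with constants $0\le c^\pm\le1$. Initially $c^\pm=1$. By Lemma 6, just after the flash we may take them to be $c^\pm E_p\Gamma^\pm(\phi_{p,l})$.

On the following component of $I_p$, apply Lemma 2 to each cosine, with
$$E=E_p,\quad G=\omega\mathbf E_{j+1},\quad\delta=\delta_{j+1},\quad\bar\eta=CL/\lambda,\quad\Lambda\gtrapprox H/t_j .$$
The relative velocities between generations $j$ and $j+1$ are nearly horizontal and of size $\asymp\nu$. By (G2) and (3.2), we may take $\bar a=Cj^5\mathfrak u$. Thus $\bar\tau\lessapprox1$ and $\mu\lessapprox\varepsilon^{s(k_2-3)}$.

Use the barriers
$$c^\pm\Big(b_0^\pm E_p+\sum_kb_k^\pm u_k^\pm\Big).$$
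By Lemma 2, (2.5) and (6.2), they cost at most $Cj^5L^3\varepsilon_{j+1}^{1/2}m$. The terms involving $\mu$ or $(\lambda/\Lambda)^{2s}$ are smaller than this for large $k_2$.

By (G1) and (G2), every line of $S_p$ spends time at least $\Delta/2$ in the core of sheet $l$. This happens when $15\Delta\le t-t_{p,l}\le25\Delta$, so every mode then has $|\eta|\ge1/\lambda$. By (2.3) and (3.2), at the end of the component
$$\tau\ge c\,\Delta\,\lambda^{-2s}\,\nu^\kappa\,\frac{\mathcal M_{j+1}}{R^2H}=c\,j^5 .$$
Therefore $|u_k^\pm|\le(e^{-cj^5}+\delta_{j+1})E_p$ at that time. Moreover
$$C\log L\,\big(e^{-cj^5}+\delta_{j+1}\big)\le1/L .$$
So at no cost we may replace the barriers by $c^\pm(\frac15\pm\frac2L)E_p$.

After three rounds, the constants $(\frac15\pm\frac2L)^3$ lie between $(1-\delta_j)\omega$ and $(1+\delta_j)\omega$. We replace the barriers by $(1\pm\delta_j)\omega E_p$ and carry them freely, using (5.3).

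**Step 4: conclusion.** Sum the barriers over $p$ and apply Lemma 1. For either value of $\omega$, the left side of (6.1) is at most
$$C\big(j^5e^{3j^2}\varepsilon_{j+1}^{1/2}+\varepsilon^3\big)\mathcal M .$$
Since $\varepsilon_{j+1}^{1/2}\le e^{-2j^3}\varepsilon^{1/2}$, this is at most $\varepsilon^{1/2}\mathcal M$ when $j_0$ is large. ∎

## 7. Proof of the theorem

All the data $f^0_{J,\omega}(0)$ are bounded below by generation $j_0$. So the estimates of §2.1 are uniform in $J$. Along a subsequence, $f_{J,\omega}$ converges with all derivatives, locally uniformly in $\{t>0\}$. The limit $f_\omega$ is a smooth solution of the equation and satisfies (2.1).

**The limits attain the datum continuously.** Fix $i$, and let $F=\sum_{j_0\le j\le i}(\mathbf E_j+\mathbf G_j)$, periodized in the Landau case. For $f=f_{J,\omega}$, (2.2) gives
$$|(\mathsf T-D_f)(f-F)|=|D_fF+c_ff|\le C_i\langle v\rangle^2 .$$
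We also have $D_f|v|^2\le C\langle v\rangle^2$. So for large $C$ the function
$$\Phi=e^{Ct}\big(\langle v\rangle^2+|x-tv|^2\big)$$
satisfies $(\mathsf T-D_f)\Phi\ge\Phi$. It tends to infinity as $|x|+|v|\to\infty$, while $f-F$ is bounded and continuous. The maximum principle therefore gives
$$|f-F|\le\|f(0)-F(0)\|_\infty+C_i\,t\,\Phi .$$
Let $J\to\infty$, then $t\to0$, then $i\to\infty$. It follows that $f_\omega(t)\to f_{\rm in}$ locally uniformly as $t\to0$, for both values of $\omega$.

**The limits are different.** Fix $j\ge j_0$, and let $S$ be the support of $\mathbf E_j(t_{j-1})$. On $S$ we have $\psi_j=1$ and $W_j=0$. Letting $J\to\infty$ in Proposition 7 gives
$$\int_Sf_0(t_{j-1})\le\varepsilon_j^{1/2}\mathcal M_j<\frac{\mathcal M_j}{200}<\big((1-\delta_j)5^{-3}-\varepsilon_j^{1/2}\big)\mathcal M_j\le\int_Sf_{5^{-3}}(t_{j-1}).$$
So $f=f_0$ and $\tilde f=f_{5^{-3}}$ solve (1.1) with the same datum and differ at every time $t_{j-1}$, $j\ge j_0$. ∎

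## References

[AGS] R. Alonso, M. P. Gualdani, W. Sun, *The $\mathcal M$-operator and uniqueness of nonlinear kinetic equations*, arXiv:2506.20775.

[D] N. Depauw, *Non unicité des solutions bornées pour un champ de vecteurs BV en dehors d'un hyperplan*, C. R. Math. Acad. Sci. Paris 337 (2003).

[DS] D. Deng, S. Sakamoto, *Uniqueness and zeroth-order analysis of weak solutions to the non-cutoff Boltzmann equation*, arXiv:2602.15601.

[F] N. Fournier, *Uniqueness of bounded solutions for the homogeneous Landau equation with a Coulomb potential*, arXiv:0909.0647.

[GHS] W. Golding, C. Henderson, L. Silvestre, *Pointwise bounds and obstructions to blowup for the Landau and Boltzmann equations*, arXiv:2605.20426.

[HJL] L.-B. He, J. Ji, W.-X. Li, *On the Boltzmann equation with soft potentials: Existence, uniqueness and smoothing effect of mild solutions*, arXiv:2410.13205.

[HST1] C. Henderson, S. Snelson, A. Tarfulea, *Local solutions of the Landau equation with rough, slowly decaying initial data*, arXiv:1909.05914.

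[HST2] C. Henderson, S. Snelson, A. Tarfulea, *Classical solutions of the Boltzmann equation with irregular initial data*, arXiv:2207.03497.

[M] H. L. Montgomery, *Ten Lectures on the Interface between Analytic Number Theory and Harmonic Analysis*, CBMS 84, AMS, 1994.

[O] OpenAI, *Nonuniqueness for the periodic hard-sphere Boltzmann equation* and *Nonuniqueness with local conservation for the hard-sphere Boltzmann equation*, preprints, 2026, github.com/openai/math.

[OBRSZ] M. Oberthaler, S. Bernet, E. Rasel, J. Schmiedmayer, A. Zeilinger, *Inertial sensing with classical atomic beams*, Phys. Rev. A 54 (1996).

[S] L. Silvestre, *A new regularization mechanism for the Boltzmann equation without cut-off*, Comm. Math. Phys. 348 (2016).

[W] W. Wang, *Weak–strong uniqueness for the Landau equation*, arXiv:2611.27178.
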